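\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\q{\mathfrak{q}}
\def\sG{\mathsf{G}}
\def\sH{\mathsf{H}}
\def\Tr{\operatorname{Trace}}
\def\vol{\operatorname{vol}}
\def\pf{\noindent\underline{Proof}: }
\title{Restriction of automorphic kernels and an Ichino-Ikeda formula on average for anisotropic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For a large class of pairs $H\subset G$ of anisotropic groups, we show that any bounded spectral multiplier of $G$ of large prime level restricts to a convolution operator on $H$, up to a power-saving error. Hence squared periods agree with a truncated Ichino-Ikeda integral when summed against arbitrary bounded coefficients $a(\pi)\overline{b(\sigma)}$. Multiplicity one is not needed. For unitary groups of any rank, this evaluates bilinear forms in central Rankin-Selberg $L$-values.
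\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a number field and let $H\subset G$ be connected anisotropic reductive groups over $F$. We give $[G]=G(F)\backslash G(\A)$ and $[H]$ their probability measures, and we fix orthogonal decompositions $L^2([G])=\bigoplus\pi$ and $L^2([H])=\bigoplus\sigma$ into irreducible representations. The restriction of $\pi$ to $[H]$ is described by the periods
$$\mathcal{P}(\phi,\phi')=\int_{[H]}\phi(h)\overline{\phi'(h)}dh,\qquad \phi\in\pi,\ \phi'\in\sigma.$$
For test functions $f$ on $G(\A)$ and $f'$ on $H(\A)$, they are packaged in the global spherical character
$$J_{\pi,\sigma}=\sum_{\phi,\phi'}\mathcal{P}(\pi(f)\phi,\sigma(f')\phi')\overline{\mathcal{P}(\phi,\phi')},$$
where $\phi$ and $\phi'$ run over orthonormal bases. For $SO(n)\subset SO(n+1)$ and $U(n)\subset U(n+1)$, Ichino and Ikeda [II] and N. Harris [Ha] predicted that, for tempered $\pi$ and $\sigma$, this is a power of $2$ times
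\begin{equation}\label{formal}
\int_{H(\A)}\Tr(\pi(h)\pi(f))\overline{\Tr(\sigma(h)\sigma(f'))}dh.
\end{equation}
The integral is a divergent Euler product, which is regularized by a central $L$-value.

In the unitary case, Beuzart-Plessis [Beu1] proved the comparison of $p$-adic spherical characters conjectured by W. Zhang, and deduced the formula under local assumptions. These were removed in [Beu2], [BLZZ] and [BCZ]. For orthogonal groups, a relative trace formula has recently been set up by Mao and Wan [MW]. For a general pair, local multiplicities are infinite and one does not expect $J_{\pi,\sigma}$ to be an Euler product. Our aim is to show that \eqref{formal} nevertheless governs the periods, in a strong statistical sense. We make the following assumption.

\begin{quote}
(H) The derived group of $G$ is absolutely almost simple. Over some finite extension $E/F$, the group $G$ has a faithful absolutely irreducible representation $V$ in which $H$ fixes a vector $e\neq0$.
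\end{quote}

It holds for $U(n)\subset U(n+1)$ with $n\geqslant1$, and for $SO(n)\subset SO(n+1)$ with $n=2$ or $n\geqslant4$. We call these the {\it Gan-Gross-Prasad pairs}. It also holds for every proper connected subgroup $H$ of an absolutely simple adjoint group $G$, because $G/H$ is then affine of positive dimension. There is no condition at the archimedean places.

Fix a large finite set of places $S$ and functions $f_S\in C_c^\infty(G(F_S))$, $f'_S\in C_c^\infty(H(F_S))$. Let $\q\notin S$ be a prime of large norm $q$, and let $\sG$ and $\sH$ be the groups of points of $G$ and $H$ over its residue field. Let $K(\q)\subset G(\A^S)$ and $K_H(\q)\subset H(\A^S)$ be the principal congruence subgroups. Writing $e_K$ for the idempotent attached to a compact group $K$, we take
$$f=f_S\otimes e_{K(\q)},\qquad f'=f'_S\otimes e_{K_H(\q)}.$$
Let $a$ be any function of $\pi$ with $|a|\leqslant1$. Set
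$$K_a(x,y)=\sum_\pi a(\pi)\sum_\phi(\pi(f)\phi)(x)\overline{\phi(y)},\qquad \Theta_a(g)=\sum_\pi a(\pi)\Tr(\pi(g)\pi(f)).$$
If $(G,H)$ is not a Gan-Gross-Prasad pair, we assume throughout that $a(\pi)=0$ when $\pi\simeq\pi\otimes\chi$ for a nontrivial automorphic character $\chi$.

Let $\|\cdot\|$ be the norm on $G(\A)$ defined in \S\ref{norms}. Let $H_X$ be the set of $h\in H(\A)$ such that $\|h\|\leqslant X$ and $h_\q\equiv1 \bmod \q$. The function
$$K_a^X(x,y)=\sum_{\gamma\in H(F)}(\mathbf{1}_{H_X}\Theta_a)(y^{-1}\gamma x),\qquad x,y\in[H],$$
is the kernel of a convolution operator on $L^2([H])$. Our main result is the following.

\begin{theo}\label{main}
There exists $\delta>0$ such that, uniformly in $\q$, in $a$ and in $1\leqslant X\leqslant q^\delta$,
$$\|K_a-K_a^X\|_{L^2([H]\times[H])}\ll|\sG|\,|\sH|^{-1/2}X^{-\delta}.$$
\end{theo}

For $a=1$, the norm of $K_a$ itself has order $|\sG||\sH|^{-1/2}$, provided $f_S$ does not vanish identically on $H(F_S)$. In that case the theorem follows at once from the geometric expansion of the kernel. For general $a$, such as the characteristic function of an arbitrary set of representations, there is no usable geometric expansion.

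Let $J^X_{\pi,\sigma}$ be the integral \eqref{formal} restricted to $H_X$. Let $\mathbf{T}_a$ be the operator on $L^2([H])$ with kernel $K_a$, and let $p_\sigma$ be the orthogonal projection onto $\sigma$.

\begin{theo}\label{bilinear}
There exists $\delta>0$ such that for all $a$ as above, all functions $b$ with $|b|\leqslant1$ and all $1\leqslant X\leqslant q^\delta$,
\begin{equation}\label{diag}
\sum_{\pi,\sigma}a(\pi)\overline{b(\sigma)}\left(J_{\pi,\sigma}-J^X_{\pi,\sigma}\right)\ll|\sG|X^{-\delta},
\end{equation}
\begin{equation}\label{offdiag}
\sum_{\sigma\neq\sigma'}\|p_\sigma\mathbf{T}_ap_{\sigma'}\|_{HS}^2\ll|\sG|^2|\sH|^{-1}q^{-\delta}.
\end{equation}
\end{theo}

For comparison, the sum of all the $J_{\pi,\sigma}$ is $|\sG|\int_{H(F_S)}f_S\overline{f'_S}$. The estimate \eqref{offdiag} concerns the phases of the periods, on which the Ichino-Ikeda formula says nothing. It means that the periods against different $\sigma$ remain almost orthogonal when $\pi$ is confined to any prescribed set.

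Now take $G=U(W\oplus^\perp E_0e)$ and $H=U(W)$, where $E_0/F$ is quadratic, $\dim W=n$ and $(e,e)=1$. Assume that $\q$ splits in $E_0$. Let $\mathcal{F}_G$ be the set of everywhere tempered $\pi$ such that $\pi(f)\neq0$ and $\pi_\q$ is supercuspidal, and define $\mathcal{F}_H$ similarly. Set
$$\mathcal{L}(\pi,\sigma)=\prod_{i=1}^{n+1}L(i,\eta_{E_0/F}^i)\cdot\frac{L(\frac12,BC(\pi)\times BC(\sigma^\vee))}{L(1,\pi,Ad)L(1,\sigma,Ad)},$$
where the Euler factors at $S\cup\{\q\}$ are omitted. Let $J_S(\pi,\sigma)$ be the part of \eqref{formal} at the places of $S$. Let $\Lambda_X(\pi,\sigma)$ be the part of \eqref{formal} away from $\q$, restricted to $\|h\|\leqslant X$. Thus $\Lambda_X$ is a truncation of the formal Euler product of $\mathcal{L}\cdot J_S$. It involves only the places in $S$ and those of norm at most $X$.

\begin{theo}\label{Lvalues}
Put $c_q=\prod_{i=1}^{n-1}(1-q^{-i})$. There exists $\delta>0$ such that for $|a|,|b|\leqslant1$ and $1\leqslant X\leqslant q^\delta$,
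$$\sum_{\pi\in\mathcal{F}_G}\sum_{\sigma\in\mathcal{F}_H}a(\pi)\overline{b(\sigma)}\Big(\mathcal{L}(\pi,\sigma)J_S(\pi,\sigma)-2c_q\Lambda_X(\pi,\sigma)\Big)\ll q^{(n+1)^2}X^{-\delta}.$$
\end{theo}

These $L$-functions have conductor $q^{2n(n+1)}$ at $\q$, so their approximate functional equations have length about $q^{n(n+1)}$. The theorem replaces them, in every bilinear form, by sums whose length is an arbitrarily small power of $q$. The factor $2$ is what one expects from a functional equation with sign $+1$. In \S\ref{applications} we also obtain a first moment with a power saving for almost every $\pi$, and an expansion property of the restriction map.

Averages of Gan-Gross-Prasad periods in arbitrary rank were computed by Nelson and Venkatesh [NV], for fixed $\pi$ and $\sigma$ in a full spectral family. Subconvex bounds are due to Nelson [Ne] and Marshall [Mar], and a first moment for $U(2,1)\times U(1,1)$ is due to Michel, Ramakrishnan and Yang [MRY]. For general pairs there is the restriction principle of Burger and Sarnak [BS]. None of these gives an asymptotic formula with arbitrary coefficients. On the other hand, our results are statements on average, at prime level, with an unspecified exponent. We do not prove the Ichino-Ikeda conjecture for any individual representation of an orthogonal group.

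The proof rests on two properties of the operator with kernel $K_a$: it is bounded, and it commutes with Hecke operators. We view $K_a$ as a function on $\sG$ and argue in two steps.

First, near the diagonal, $K_a$ is close to an invariant kernel. This is quantum ergodicity in the level aspect, in the spirit of [AL], [BLL] and [BMMP]. We obtain a power saving by using an amplifier, as in [IS].

Second, away from rational points of small height, $K_a$ has almost no mass on $\sH$. We prove this by an induction over partially defined linear maps. Inductive non-concentration arguments with Hecke operators are familiar from arithmetic quantum unique ergodicity, see [BL] and [SS]. The usual obstacle is that a large subgroup contains many Hecke returns. We get around it with an operator norm inequality, of a kind used by Popa [Po], which requires only that these returns form a small proportion of the total.

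Section \ref{prelim} fixes notations and proves a counting lemma. Sections \ref{near} and \ref{far} carry out the two steps. The theorems and their corollaries are proved in section \ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{General notations and conventions}

We enlarge $E$ so that it is Galois over $\mathbb{Q}$ and splits $G$. Since $G$ is anisotropic, it acts on the $F$-vector space $V$ with determinant $1$. It is therefore closed in $\mathrm{End}_F(V)$. Bases of $V$ over $E$ and of $E$ over $F$ give integral models of $V$, $G$ and $H$.

The set $S$ contains the archimedean places. We take it so large that, outside $S$, the models of $G$ and $H$ are reductive and $G$ splits over the integers of $E$. We also require
$$G(\A)=G(F)G(F_S)K^S,\qquad K^S=\prod_{v\notin S}K_v,\quad K_v=G(\mathcal{O}_v),$$
and the same for $H$. For $v\in S$ we fix a maximal compact subgroup $K_v$, special if $v$ is finite. Haar measures are factorized so that $G(\mathcal{O}_v)$ and $H(\mathcal{O}_v)$ have volume $1$ for $v\notin S$.

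Put $\Gamma=G(F)\cap K^S$ and choose a relatively compact fundamental domain $\Omega$ for $\Gamma$ in $G(F_S)$. Then $\Omega\times K^S$ is a fundamental domain for $G(F)$ in $G(\A)$, and $\vol(\Omega)=1$. We define $\Omega_H$ in the same way.

Implied constants depend only on the fixed data, including $f_S$ and $f'_S$. They never depend on $\q$, $a$, $b$ or $X$. The letters $c$ and $A$ denote a small and a large positive constant, which may change from line to line. We always assume $q$ large. By [DM], $f_S$ is a finite sum of convolutions of any prescribed number of test functions. Hence the spectral sums in this paper converge absolutely and uniformly.

\subsection{Norms and reduction modulo $\q$}\label{norms}

For $g\in G(\A)$ set $\|g\|=\prod_v\|g_v\|$, where $\|g_v\|$ is the operator norm on $V\otimes_FF_v$ for the sup norm. Define $\|g\|_{ad}$ in the same way from the action by conjugation on $\mathrm{End}_E(V)$. These norms are submultiplicative, at least $1$, and bi-invariant under $K^S$. If $v\notin S$ and $g_v\notin K_v$, then $\|g_v\|\geqslant q_v$.

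We have $\|g^{-1}\|\ll\|g\|^A$, and likewise for $\|\cdot\|_{ad}$. The ball $\|g\|\leqslant Y$ has volume $O(Y^A)$ and contains $O(Y^A)$ rational points, in $G$ as well as in $H$ (see [Beu1, Appendix A]). On $G(F)$, the norm is polynomially equivalent to the Weil height. If $\gamma\in G(F)$ and $\gamma e_1=e_1'$, where $e_1,e_1'\in V$ are nonzero of height at most $M$, then
\begin{equation}\label{adnorm}
\|\gamma\|\ll(M\|\gamma\|_{ad})^A.
\end{equation}
Indeed, for a vector $u$ and a linear form $\lambda$, we have $\lambda(e_1)\gamma u=\gamma(u\otimes\lambda)\gamma^{-1}e_1'$.

We call a number, vector or matrix over $E$ {\it small} if its height is at most $q^\epsilon$. Statements about small objects are meant to hold once $\epsilon$ is below a threshold depending only on the fixed data. A nonzero small number is a unit at all places above $\q$. Moreover, a bounded number of field operations multiplies $\epsilon$ by a bounded factor. Writing a bar for reduction modulo $\q$, we deduce the following.

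\begin{lem}\label{lift}
\begin{enumerate}
\item[(i)] Reduction is defined and injective on small vectors and small matrices.
\item[(ii)] A small element of $\mathrm{End}_E(V)$ whose reduction lies in $\sG$ (resp. $\sH$) belongs to $G(F)$ (resp. $H(F)$).
\item[(iii)] For every $y\in[G]$, the map $g\mapsto yg$ is injective on $\{g:\ \|g\|\leqslant q^\epsilon,\ g_\q\equiv1\bmod\q\}$.
\end{enumerate}
\end{lem}

\pf For (i), apply the preceding remark to the coordinates of a difference. For (ii), apply it to the values of the equations defining $G$ and $H$. For (iii), take $y\in\Omega\times K^S$. If $yg=\gamma yg'$ with $\gamma\in G(F)$, then $\gamma$ is small and $\overline\gamma=1$, so $\gamma=1$. $\blacksquare$

\subsection{Spectral gap and a counting lemma}

Let $L^2_{00}([G])$ be the orthogonal complement of the automorphic characters. We use property $(\tau)$ in the following form. It is due to Oh [Oh] in local rank at least two and to Clozel [Cl] in general. See [COU] and [GMO, \S3] for the uniformity in $v$.

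\begin{theo}\label{tau}
There exist $\theta>0$ and constants $c_v$, almost all equal to $1$, such that
$$\|\pi_v(e_{K_v})\pi_v(g)\pi_v(e_{K_v})\|\leqslant c_v\|g\|_{ad}^{-\theta}$$
for every irreducible $\pi\subset L^2_{00}([G])$, every place $v$ and every $g\in G(F_v)$.
\end{theo}

The next lemma shows that few rational points carry one given subspace to another. Its proof follows ideas of [BLS] and [GN].

\begin{lem}\label{count}
Let $C\subset G(F_S)$ be compact and put $\mathcal{C}=C\times K^S$. For all $E$-subspaces $U,U'\subset V$ with $0\neq U\neq V$, and all measurable $\psi\geqslant0$ on $G(\A)$,
$$\sum_{\gamma\in G(F),\ \gamma U=U'}\ \int_{\mathcal{C}\times\mathcal{C}}\psi(y^{-1}\gamma^{-1}x)dxdy\ll_C\int_{G(\A)}\psi(g)\|g\|_{ad}^{-\theta}dg.$$
\end{lem}

\pf We may assume that $C$ is right invariant under $\prod_{v\in S}K_v$. The left side is $\int\psi(g)\nu(g)dg$, where
$$\nu(g)=\sum_{\gamma U=U'}\vol\{y\in\mathcal{C}:\ \gamma yg\in\mathcal{C}\}.$$
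Fix $g$. Let $p$ be a large rational prime which splits completely in $E$, and let $r$ be a place of $F$ above $p$. Then $g_r\in K_r$, and we may replace $g_r$ by $1$ without changing $\nu(g)$.

Reduce $V$ and the saturated lattice in $U$ modulo a place of $E$ above $r$. Let $Q\subset G(\mathbb{F}_p)$ be the stabilizer of the reduction of $U$, and let $I$ be its index. The elements $\gamma$ contributing to $\nu(g)$ lie in $K_r$ and reduce into a single coset $\gamma_0Q$. Let $\mathcal{C}_1$ and $\mathcal{C}_2$ be the sets of $y\in\mathcal{C}$ for which $y_r$ reduces into $Q$ and $\gamma_0Q$ respectively. Put $\Psi_i(y)=\sum_{\gamma\in G(F)}\mathbf{1}_{\mathcal{C}_i}(\gamma y)$. Then
$$\nu(g)=I\sum_{\gamma U=U'}\vol\{y\in\mathcal{C}_1:\ \gamma yg\in\mathcal{C}_2\}\leqslant I\langle R(g)\Psi_2,\Psi_1\rangle.$$
We have $\Psi_i\ll1$ and $\int\Psi_i\ll I^{-1}$. Also $\Psi_i$ is $K_v$-invariant for $v\neq r$. By Theorem \ref{tau}, the components in $L^2_{00}([G])$ therefore contribute $O(\|g\|_{ad}^{-\theta})$ to the right side.

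Let $G^{sc}$ be the simply connected cover of the derived group, and let $G^+$ be the image of $G^{sc}(\mathbb{F}_p)$. For large $p$, the group $G^+$ acts irreducibly on the reduction of $V$, so $G^+\not\subset Q$. As it is generated by elements of order $p$, we get $[G^+:G^+\cap Q]\geqslant p$. Hence the average of $\Psi_i$ under $G^{sc}(\mathcal{O}_r)$ is $O(1/p)$, and its squared $L^2$-norm is $O(1/pI)$. Automorphic characters are trivial on the perfect group $G^{sc}(F_r)$, so they contribute $O(1/p)$. Letting $p\to\infty$ gives $\nu(g)\ll\|g\|_{ad}^{-\theta}$. $\blacksquare$

\subsection{Amplifiers}\label{amplifiers}

For an operator $t$ on $L^2([G]/K(\q))$, write $\|t\|_{op}$ for its operator norm and put $\|t\|_2=|\sG|^{-1/2}\|t\|_{HS}$. Lemma \ref{lift}(iii) gives $\|R(f)\|_2\ll1$.

Let $L=q^\epsilon$, and let $\mathcal{V}$ be a set of $P$ places outside $S$ with norms in $[L,2L]$. For $v\in\mathcal{V}$ take a double coset $D_v=K_v\mu_v(\varpi_v)K_v$, where the cocharacters $\mu_v$ are bounded independently of $v$. Set
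$$u_v=\vol(D_v)^{-1/2}\mathbf{1}_{D_v},\qquad T_v=R(u_v),\qquad \mathcal{T}=\frac1P\sum_{v\in\mathcal{V}}T_vT_v^*.$$
The norm of convolution by $u_v$ on $L^2(G(F_v))$ is the integral of $u_v$ against the Harish-Chandra function. By Macdonald's formula [Mac] it is bounded uniformly in $v$. In particular $\|u_v*u_v^*\|_{L^2}\ll1$.

\begin{lem}\label{variance}
We have $\|(1-\mathcal{T})R(f)\|_2\ll P^{-1/2}$.
\end{lem}

\pf By Lemma \ref{lift}(iii), the Hilbert-Schmidt norm is the $L^2$-norm of the corresponding test function. The function $u_v*u_v^*-\mathbf{1}_{K_v}$ vanishes on $K_v$. As functions on $G(\A^S)$, these therefore have disjoint supports for different $v$, and their norms are bounded. $\blacksquare$

\begin{lem}\label{twist}
Let $(G,H)$ be a Gan-Gross-Prasad pair. Let $p_{tw}$ be the projection onto the sum of those $\pi$ such that $\pi\simeq\pi\otimes\chi$ for an automorphic character $\chi\neq1$ trivial on $K_\q$. Then $\|p_{tw}R(f)\|_2\ll q^{-c}$.
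\end{lem}

\pf The character $\chi$ factors through the determinant in the unitary case, and through the spinor norm in the orthogonal case. Its order divides $n+1$ in the first case (compare central characters) and $2$ in the second. If $\pi(f)\neq0$, then $\chi$ is unramified outside $S$. So $\chi$ lies in a finite set independent of $\q$.

Fix such a $\chi$. By Chebotarev's theorem, there is a set of places of positive density at which $\chi$ is a constant different from $1$ on some $D_v$. Indeed, take the double coset of $\mathrm{diag}(\varpi_v,1,\ldots,1)$ at a split place in the unitary case, and that of $\mathrm{diag}(\varpi_v,1,\ldots,1,\varpi_v^{-1})$ in the orthogonal case. The operator $T_v$ then vanishes on every $\pi$ such that $\pi\simeq\pi\otimes\chi$. Now apply Lemma \ref{variance} to these places. $\blacksquare$

\medskip

From now on, $\mathcal{V}$ is the set of all places of norm in $[L,2L]$ lying above rational primes which split completely in $E$. We take for $\mu_v$ a fixed coroot. Then $P\gg L/\log L$ and $T_v^*=T_v$. For $g\in D_v$ we have $\|g\|_{ad}\geqslant L$ and $\|g\|\ll L^A$.

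\section{The kernel near the diagonal}\label{near}

Let $t$ be the operator on $L^2([G]/K(\q))$ with kernel $K_a$. It commutes with the $T_v$ and with the right action of $\sG$. We have
\begin{equation}\label{tbounds}
\|t\|_{op}\ll1,\qquad\|t\|_2\ll1,\qquad\|(1-\mathcal{T})t\|_2\ll P^{-1/2},\qquad\mathcal{T}t=\frac1P\sum_vT_vtT_v.
\end{equation}

\subsection{Approximate invariance}

Let $G'$ be the group of $g\in G(\A)$ with $g_\q\in K_\q$. For $g\in G'$, let $g^\circ$ be obtained by replacing $g_\q$ by $1$. Set
$$\kappa_t(y,g)=|\sG|^{-1}K_a(yg^\circ,y),\qquad\Phi(g)=\int_{[G]}\kappa_t(y,g)dy=|\sG|^{-1}\Theta_a(g^\circ).$$
The function $\Phi$ is bi-invariant under $K^S$. Lemma \ref{lift}(iii) gives
\begin{equation}\label{bessel}
\int_{\|g\|\leqslant q^\epsilon}|\Phi(g)|^2dg\leqslant\int_{[G]}\int_{\|g\|\leqslant q^\epsilon}|\kappa_t(y,g)|^2dgdy\leqslant\|t\|_2^2.
\end{equation}
The same inequality holds for $(1-\mathcal{T})t$ and $p_{tw}t$ in place of $t$.

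\begin{prop}\label{invariance}
There exists $\epsilon_0>0$ such that
$$\int_{[G]}\int_{\|g\|\leqslant q^{\epsilon_0}}|\kappa_t(y,g)-\Phi(g)|^2dgdy\ll q^{-c}.$$
\end{prop}

\pf For a Gan-Gross-Prasad pair, Lemma \ref{twist} and \eqref{bessel} allow us to assume that $p_{tw}t=0$. Let $w$ be the restriction of $\kappa_t-\Phi$ to $\|g\|\leqslant q^{\epsilon_0}$.

We first check that $w(\cdot,g)\in L^2_{00}([G])$. This function has mean zero and is $K_\q$-invariant. For a character $\chi\neq1$ trivial on $K_\q$, its inner product with $\chi$ is a combination of the numbers $a(\pi)\langle\pi(g^\circ)\pi(f)\phi,\chi\phi\rangle$. These vanish because $\pi\not\simeq\pi\otimes\chi$.

Take $L=q^{2\epsilon_0}$. For $v\in\mathcal{V}$, the group $G(F_v)\times G(F_v)$ acts unitarily on $L^2([G]\times G')$ by
$$(\varrho(g_1,g_2)w)(y,g)=w(yg_2,g_2^{-1}gg_1).$$
We have $\kappa_{T_vtT_v}=\varrho(u_v\otimes u_v)\kappa_t$. Put $w_v=\varrho(u_v\otimes u_v)w$, which is supported in $\|g\|\ll L^A$. For $\epsilon_0$ small enough, \eqref{tbounds} and \eqref{bessel} give
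\begin{equation}\label{amp1}
\|w\|^2=\langle\kappa_t,w\rangle\ll P^{-1/2}\|w\|+\Big\|\frac1P\sum_vw_v\Big\|.
\end{equation}
Each of the two factors $G(F_v)$ acts by a multiple of the regular representation. For the second factor, this is seen in the coordinates $(yg,g)$. Hence $\|w_v\|\ll\|w\|$.

Since $q_v>q^{\epsilon_0}$, the function $w$ is supported where $g_v\in K_v$. So for $v\neq v'$, the product $w_v\overline{w_{v'}}$ is supported where $g_v\in K_v$ and $g_{v'}\in K_{v'}$. When $g_v\in K_v$, the integration over $g_1$ is confined to one coset of $K_v$, and we find
$$w_v(y,g)=\frac1{\vol(D_v)}\int_{D_v}w(yg_2,g)dg_2.$$
By Theorem \ref{tau}, this averaging operator has norm $O(L^{-\theta})$ on $L^2_{00}([G])$. Thus $\langle w_v,w_{v'}\rangle\ll L^{-2\theta}\|w\|^2$. Now \eqref{amp1} gives $\|w\|\ll P^{-1/2}+L^{-\theta}$. $\blacksquare$

\subsection{The kernel as a function on $\sG$}

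We have $[G]/K(\q)=\Gamma\backslash(G(F_S)\times\sG)$. As $t$ commutes with $\sG$, we can write
$$K_a((x,g_1),(y,g_2))=|\sG|\,k(x,y;g_1g_2^{-1}),\qquad x,y\in G(F_S),\ g_1,g_2\in\sG.$$
The function $k$ satisfies
\begin{equation}\label{equiv}
k(\gamma x,\gamma'y;\overline\gamma g\overline{\gamma'}^{\,-1})=k(x,y;g),\qquad\gamma,\gamma'\in\Gamma.
\end{equation}
Let $\gamma\in G(F)$ be small and let $x,y\in G(F_S)\times K^S$. The definitions give
$$\kappa_t(y,y^{-1}\gamma^{-1}x)=k(x_S,y_S;\overline\gamma).$$
Accordingly we put $k^0(x,y;\gamma)=\Phi(y^{-1}\gamma^{-1}x)$.

Fix $\rho>0$ much smaller than $\epsilon_0$ and set $R=q^\rho$. Let $B_Y$ be the set of $\gamma\in G(F)$ with $\|\gamma\|\leqslant Y$.

\begin{cor}\label{short}
Let $C\subset G(F_S)$ be compact. Then
\begin{equation}\label{short1}
\sum_{\gamma\in B_{R^2}}\int_{C\times C}|k(x,y;\overline\gamma)-k^0(x,y;\gamma)|^2dxdy\ll_Cq^{-c}.
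\end{equation}
If $e_1,e_1'\in V$ are nonzero of height at most $M$, then for all $Y>0$,
\begin{equation}\label{short2}
\sum_{\gamma\in B_{R^2}\setminus B_Y,\ \gamma e_1=e_1'}\ \int_{C\times C}|k^0(x,y;\gamma)|^2dxdy\ll_CM^AY^{-c}\|t\|_2^2.
\end{equation}
\end{cor}

\pf Consider the map $(\gamma,x,y)\mapsto(y,y^{-1}\gamma^{-1}x)$ from $G(F)\times(C\times K^S)^2$ to $[G]\times G(\A)$. It preserves measures locally and has fibers of bounded size. For $\gamma\in B_{R^2}$, the element $g=y^{-1}\gamma^{-1}x$ has norm at most $q^{\epsilon_0}$. So \eqref{short1} follows from Proposition \ref{invariance}.

For the terms in \eqref{short2}, the inequality \eqref{adnorm} gives $\|g\|_{ad}^{-\theta}\ll M^AY^{-c}$. Apply Lemma \ref{count} with $U=Ee_1$ and $U'=Ee_1'$. For $\psi$ we take the restriction of $|\Phi|^2$ to the set where this inequality holds and $\|g\|\leqslant q^{\epsilon_0}$. We conclude by \eqref{bessel}. $\blacksquare$

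\section{The kernel away from the diagonal}\label{far}

\subsection{Operators with coefficients in the group algebra}

Identify $L^2([G]/K(\q))$ with $L^2(\Omega)\otimes L^2(\sG)$. An operator commuting with the right action of $\sG$ has the form $\sum_gt(g)\otimes g$, where $g$ acts by left translation. Its norm is given by $\|t\|_2^2=\sum_g\|t(g)\|_{HS}^2$. For our operator $t$, the kernel of $t(g)$ is $k(\cdot,\cdot;g)$.

On $\C[\sG]$ we use the $\ell^2$-norm $\|\cdot\|_2$ and the operator norm of the regular representation. Restriction to a subgroup does not increase the operator norm, since it is a compression. The same is then true for restriction to a coset. For $\xi,\eta\in L^\infty(\Omega)$ bounded by $1$, define
$$t_{\eta,\xi}=\sum_g\langle t(g)\xi,\eta\rangle g\in\C[\sG].$$
Then $\|t_{\eta,\xi}\|_2\leqslant\|t_{\eta,\xi}\|_{op}\ll1$.

Let $u$ be a compactly supported bi-$K^S$-invariant function on $G(\A^S)$, supported in $K_\q$ at $\q$. For $x\in\Omega$, each coset in $G(\A^S)/K^S$ contains exactly one $\gamma\in G(F)$ with $\gamma^{-1}x\in\Omega$. Hence
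\begin{equation}\label{hecke}
R(u)=\sum_{\gamma\in G(F)}u(\gamma)\tau_\gamma\otimes\overline\gamma,\qquad(\tau_\gamma\xi)(x)=\xi(\gamma^{-1}x),
\end{equation}
where $\xi$ is extended by zero outside $\Omega$. Note that $\tau_\gamma=0$ unless $\gamma_S\in\Omega\Omega^{-1}$.

\subsection{Non-concentration}

A {\it frame} of length $j$ is a family $\mathbf{p}=(e_i,e_i')_{1\leqslant i\leqslant j}$ of pairs of vectors in $V$, such that $e_1,\ldots,e_j$ are linearly independent over $E$. Its height is the largest height of these vectors. For a small frame we set
$$Y_{\mathbf{p}}=\{g\in\sG:\ g\overline{e_i}=\overline{e_i'}\text{ for all }i\}.$$
This set is either empty or a coset of a subgroup of $\sG$.

\begin{prop}\label{nonconc}
For $1\leqslant j\leqslant\dim_EV$ there exists $\epsilon_j>0$ with the following property. For every frame $\mathbf{p}$ of length $j$ and height at most $q^{\epsilon_j}$, and all $\xi,\eta$ bounded by $1$,
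$$\|t_{\eta,\xi}\mathbf{1}_{Y_{\mathbf{p}}\setminus\overline{B_R}}\|_2\ll q^{-\epsilon_j}.$$
\end{prop}

\pf We may assume that $Y=Y_{\mathbf{p}}$ is nonempty. Let $U$ be the span of the $e_i$ and let $\ell:U\to V$ be the linear map with $\ell(e_i)=e_i'$. This map is injective. Indeed, a nontrivial relation among the $e_i'$ can be chosen with small coefficients. It then holds among the $e_i$ modulo $\q$, hence exactly, which is impossible. Put $U'=\ell(U)$.

We use descending induction on $j$. If $U=V$, then $Y=\{\overline\ell\}$. By Lemma \ref{lift}(ii), $\ell$ belongs to $B_R$ when $\epsilon_j$ is small, and there is nothing to prove.

Assume now that $U\neq V$ and that the result holds for $j+1$. Let $L=q^\epsilon$, with $\epsilon$ to be chosen, and assume that $\mathbf{p}$ has height at most $L$. The exponents $A$ and $c$ below do not depend on $\epsilon$. Write
$$s=t_{\eta,\xi}\mathbf{1}_Y=s^0+s^\flat,\qquad s^0=s\mathbf{1}_{\overline{B_R}}.$$
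We have $\|s\|_{op}\ll1$, and we must bound $\|s^\flat\|_2$.

\medskip
{\it Step 1: amplification.} Let $\eta\otimes\xi^*$ denote the rank one operator $\langle\cdot,\xi\rangle\eta$. For $z\in\C[\sG]$ put
$$\mathcal{M}(z)=\frac1P\sum_vT_v\big((\eta\otimes\xi^*)\otimes z\big)T_v.$$
We have $\|s^\flat\|_2^2=\langle t,(\eta\otimes\xi^*)\otimes s^\flat\rangle$. So \eqref{tbounds} gives
\begin{equation}\label{amp2}
\|s^\flat\|_2^2\ll P^{-1/2}+\|\mathcal{M}(s^\flat)\|_2.
\end{equation}
Set $m^{v,v'}_\eta(\gamma)=(u_{v'}*u_v)(\gamma)\langle\tau_\gamma\eta,\eta\rangle$, and define $m_\xi^{v,v'}$ similarly. These functions are bounded and supported in $\|\gamma\|\ll L^A$. Applying \eqref{hecke} to $T_{v'}T_v$, we get
\begin{equation}\label{expand}
\langle\mathcal{M}(z),\mathcal{M}(z')\rangle=\frac1{P^2}\sum_{v,v'}\sum_{\gamma,\gamma'\in G(F)}m_\eta^{v,v'}(\gamma)\overline{m_\xi^{v,v'}(\gamma')}\,\langle\overline\gamma z\overline{\gamma'}^{\,-1},z'\rangle.
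\end{equation}
Call $(\gamma,\gamma')$ {\it aligned} if $\gamma'U=U$ and $\gamma\ell=\ell\gamma'$ on $U$. Let $Q(z,z')$ be the contribution of the aligned pairs to \eqref{expand}.

The form $Q$ is positive semidefinite. To see this, use \eqref{hecke} to expand
$$\mathcal{M}(z)=\frac1P\sum_v\sum_{\gamma_1,\gamma_2}u_v(\gamma_1)u_v(\gamma_2)\big(\tau_{\gamma_1}\eta\otimes(\tau_{\gamma_2}\xi)^*\big)\otimes\overline{\gamma_1}z\overline{\gamma_2}^{\,-1}.$$
Group the terms according to the partially defined map $\ell_1=\gamma_1\ell\gamma_2^{-1}$, so that $\mathcal{M}(z)=\sum_{\ell_1}\mathcal{M}_{\ell_1}(z)$. Two pairs $(\gamma_1,\gamma_2)$ and $(\gamma_3,\gamma_4)$ give the same $\ell_1$ exactly when $(\gamma_3^{-1}\gamma_1,\gamma_4^{-1}\gamma_2)$ is aligned. By Lemma \ref{lift}(i), the expansion \eqref{hecke} of $T_{v'}^*T_v$ is obtained from those of $T_{v'}$ and $T_v$ by multiplying in $G(F)$. It follows that
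$$Q(z,z')=\sum_{\ell_1}\langle\mathcal{M}_{\ell_1}(z),\mathcal{M}_{\ell_1}(z')\rangle.$$

\medskip
{\it Step 2: pairs which are not aligned.} Take $z=z'=s^\flat$ in \eqref{expand}. The inner product involves only elements $g\in Y\setminus\overline{B_R}$ which also satisfy $g\overline{\gamma'e_i}=\overline{\gamma e_i'}$ for all $i$.

Suppose first that $\gamma'U=U$. By Cramer's rule, $\gamma'e_i$ has small coordinates in the basis $(e_1,\ldots,e_j)$. If such a $g$ exists, then $\ell(\gamma'e_i)\equiv\gamma e_i'$ modulo $\q$. By Lemma \ref{lift}(i) these vectors are equal, and so the pair is aligned.

Suppose now that $\gamma'U\neq U$, and choose $i$ with $\gamma'e_i\notin U$. Adding $(\gamma'e_i,\gamma e_i')$ to $\mathbf{p}$ gives a frame $\mathbf{p}'$ of length $j+1$ and height $O(L^A)$, with $g\in Y_{\mathbf{p}'}\setminus\overline{B_R}$. If $\epsilon$ is small compared with $\epsilon_{j+1}$, the induction hypothesis and the Cauchy-Schwarz inequality give
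\begin{equation}\label{step2}
\|\mathcal{M}(s^\flat)\|_2^2=Q(s^\flat,s^\flat)+O(L^Aq^{-\epsilon_{j+1}}).
\end{equation}

\medskip
{\it Step 3: from $s^\flat$ to $s$.} Since $Q(s^0,s^0)\geqslant0$, we have
$$Q(s^\flat,s^\flat)\leqslant Q(s,s)+2|Q(s^0,s^\flat)|.$$
An element $\overline\beta\in Y$ with $\beta\in B_R$ contributes to $Q(s^0,s^\flat)$ only if $\gamma\beta\gamma'^{-1}\notin B_R$ for some pair occurring in \eqref{expand}. This forces $\|\beta\|\gg RL^{-A}$. Moreover $\beta e_1=e_1'$, by Lemma \ref{lift}(i). By \eqref{short1} and \eqref{short2}, the sum of $|s(\overline\beta)|^2$ over these $\beta$ is $O(L^Aq^{-c})$. Hence
\begin{equation}\label{step3}
Q(s^\flat,s^\flat)\leqslant Q(s,s)+O(L^Aq^{-c}).
\end{equation}

\medskip
{\it Step 4: aligned pairs.} Fix $v$ and $v'$. For $\iota\in GL(U)$ define elements of $\C[\sG]$ by
$$x_\iota=\sum_{\gamma\ell=\ell\iota}m_\eta^{v,v'}(\gamma)\overline\gamma,\qquad y_\iota=\sum_{\gamma'|_U=\iota}m_\xi^{v,v'}(\gamma')\overline{\gamma'}.$$
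The term of $P^2Q(s,s)$ indexed by $(v,v')$ is $\sum_\iota\langle x_\iota sy_\iota^*,s\rangle$. The boundedness of $s$ now enters, through the inequality
$$|\langle x_\iota sy_\iota^*,s\rangle|=|\langle x_\iota s,sy_\iota\rangle|\leqslant\|s\|_{op}^2\|x_\iota\|_2\|y_\iota\|_2.$$
As $\ell$ is injective, each $\gamma$ occurs for at most one $\iota$. By Lemma \ref{lift}(i) and the Cauchy-Schwarz inequality, the term is therefore
$$\ll\Big(\sum_{\gamma U'=U'}|m_\eta^{v,v'}(\gamma)|^2\Big)^{1/2}\Big(\sum_{\gamma'U=U}|m_\xi^{v,v'}(\gamma')|^2\Big)^{1/2}.$$
Apply Lemma \ref{count} with $\psi=\mathbf{1}_{C_1}\otimes|u_{v'}*u_v|^2$, where $C_1\subset G(F_S)$ is a large compact set. It bounds both sums by a constant times
$$\int_{G(\A^S)}|(u_{v'}*u_v)(g)|^2\|g\|_{ad}^{-\theta}dg.$$
This integral is $O(1)$ if $v=v'$, and at most $L^{-2\theta}$ otherwise. Thus
\begin{equation}\label{step4}
Q(s,s)\ll P^{-1}+L^{-2\theta}.
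\end{equation}

Finally, choose $\epsilon$ so small that the error terms in \eqref{step2} and \eqref{step3} are $O(L^{-1})$. Then \eqref{amp2} and \eqref{step4} give $\|s^\flat\|_2^2\ll P^{-1/2}+L^{-\theta}$. Any $\epsilon_j$ which is small enough compared with $\epsilon$ has the required property. $\blacksquare$

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{main}}

The set $\Omega_H$ has measure zero in $G(F_S)$, so we first need pointwise versions of our estimates. By [DM] and linearity, we may assume that $f_S=f_1*f_0*f_2$. Let $t_0$, $k_0$ and $k_0^0$ be the objects attached to $f_0$ and to the same function $a$. Then
\begin{equation}\label{smooth}
k(x,y;g)=\int_{G(F_S)^2}f_1(x^{-1}x_1)k_0(x_1,y_1;g)f_2(y_1^{-1}y)dx_1dy_1.
\end{equation}
The same formula expresses $k^0$ in terms of $k_0^0$. For $x,y\in\Omega_H$, the integration is over a fixed compact set. Corollary \ref{short} and the Cauchy-Schwarz inequality therefore give, uniformly for such $x$ and $y$,
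\begin{equation}\label{p1}
\sum_{\gamma\in B_{R^2}}|k(x,y;\overline\gamma)-k^0(x,y;\gamma)|^2\ll q^{-c},
\end{equation}
\begin{equation}\label{p2}
\sum_{\gamma\in H(F)\cap(B_{R^2}\setminus B_Y)}|k^0(x,y;\gamma)|^2\ll Y^{-c}\|t_0\|_2^2.
\end{equation}
In \eqref{p2} we have used that $H$ fixes $e$.

Next, cover the range of each variable in \eqref{smooth} by finitely many $\Gamma$-translates of $\Omega$, and use \eqref{equiv}. This writes $k(x,y;g)$ as a finite sum of terms $(t_0)_{\eta,\xi}(\overline\gamma^{\,-1}g\overline{\gamma'})$. Here $\gamma$ and $\gamma'$ lie in a fixed finite subset of $\Gamma$, and $\xi,\eta$ are uniformly bounded. If $g\in\sH\setminus\overline{B_{R^2}}$, then $\overline\gamma^{\,-1}g\overline{\gamma'}$ lies in $Y_{\mathbf{p}}\setminus\overline{B_R}$, where $\mathbf{p}=(\gamma'^{-1}e,\gamma^{-1}e)$. Proposition \ref{nonconc} with $j=1$ gives
\begin{equation}\label{p3}
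\sum_{h\in\sH\setminus\overline{B_{R^2}}}|k(x,y;h)|^2\ll q^{-c}.
\end{equation}

By Lemma \ref{lift}, reduction is a bijection from $H(F)\cap B_{R^2}$ onto $\sH\cap\overline{B_{R^2}}$. Suppose that $X\leqslant q^\delta$ with $\delta$ small. Then $\|y^{-1}\gamma^{-1}x\|\leqslant X$ implies $\gamma\in B_{R^2}$, while $\|y^{-1}\gamma^{-1}x\|>X$ implies $\|\gamma\|\gg X^c$.

Define $k^X(x,y;h)$ to be $k^0(x,y;\gamma)$ if $h=\overline\gamma$ for some $\gamma\in H(F)$ with $\|y^{-1}\gamma^{-1}x\|\leqslant X$, and to be $0$ otherwise. The definition of $K_a^X$ reads
$$K_a^X((x,h_1),(y,h_2))=|\sG|\,k^X(x,y;h_1h_2^{-1}).$$
Consequently
$$\|K_a-K_a^X\|^2_{L^2([H]\times[H])}=\frac{|\sG|^2}{|\sH|}\int_{\Omega_H\times\Omega_H}\sum_{h\in\sH}|k(x,y;h)-k^X(x,y;h)|^2dxdy.$$
By \eqref{p1}, \eqref{p2} and \eqref{p3}, the inner sum is $O(q^{-c}+X^{-c})$. $\blacksquare$

\subsection{Proof of Theorem \ref{bilinear}}

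Let $K_b$ be the kernel on $[H]\times[H]$ attached to $b$ and $f'$. By Lemma \ref{lift}(iii), we have $\|K_b\|_{L^2}\ll|\sH|^{1/2}$. By definition, $\langle K_a,K_b\rangle=\sum a(\pi)\overline{b(\sigma)}J_{\pi,\sigma}$. Unfolding gives
$$\langle K_a^X,K_b\rangle=\int_{H_X}\Theta_a(h)\int_{[H]}\overline{K_b(yh,y)}dydh=\sum_{\pi,\sigma}a(\pi)\overline{b(\sigma)}J^X_{\pi,\sigma}.$$
So \eqref{diag} follows from Theorem \ref{main}. The operator with kernel $K_a^X$ is a convolution operator, hence preserves each $\sigma$. Taking for $X$ a small power of $q$ gives \eqref{offdiag}, after decreasing $\delta$. $\blacksquare$

\subsection{Proof of Theorem \ref{Lvalues}}

Let $\pi\in\mathcal{F}_G$ and $\sigma\in\mathcal{F}_H$. Their base changes are cuspidal, since they are supercuspidal above $\q$. The component group of $\pi\boxtimes\sigma^\vee$ therefore has order $4$. By the Ichino-Ikeda formula for everywhere tempered representations ([BLZZ], [BCZ]), the global spherical character for the Tamagawa measures is $\frac14\mathcal{L}(\pi,\sigma)$ times the local integrals at $S\cup\{\q\}$.

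Unitary groups have Tamagawa number $2$. Passing to probability measures thus leaves the global spherical character unchanged, and divides the product of the local integrals by $2$. Hence
$$J_{\pi,\sigma}=\tfrac12\mathcal{L}(\pi,\sigma)J_S(\pi,\sigma)J_\q,$$
where $J_\q$ is the factor of \eqref{formal} at $\q$.

Let $Z$ be the center of $G(F_\q)=GL_{n+1}(F_\q)$. The representation $\pi_\q$ is compactly induced from an extension to $ZK_\q$ of a cuspidal representation $\pi_0$ of $\sG$. The function $\Tr(\pi_\q(g)\pi_\q(f_\q))$ is supported on $ZK_\q$, and on $K_\q$ it is the character of $\pi_0$. Similarly, $\sigma_\q$ comes from a cuspidal representation $\sigma_0$ of $\sH$.

Since $H(F_\q)\cap ZK_\q=H(\mathcal{O}_\q)$, we get $J_\q=\dim\mathrm{Hom}_{\sH}(\sigma_0,\pi_0)$. This equals $1$, because $\pi_0$ restricts to the Gelfand-Graev representation of $\sH$ (see [Ge]). So
\begin{equation}\label{JL}
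J_{\pi,\sigma}=\tfrac12\mathcal{L}(\pi,\sigma)J_S(\pi,\sigma).
\end{equation}

Put $d_m=\prod_{i=1}^{m-1}(q^i-1)$, so that $\dim\pi_0=d_{n+1}$ and $\dim\sigma_0=d_n$. Then
$$J^X_{\pi,\sigma}=d_{n+1}d_n|\sH|^{-1}\Lambda_X(\pi,\sigma)=c_q\Lambda_X(\pi,\sigma).$$
The theorem now follows from \eqref{diag}. $\blacksquare$

\subsection{Two corollaries}\label{applications}

In this paragraph we assume that $G$ is compact at all archimedean places. We take $f_S=e_{K'}$ and $f'_S=e_{K'\cap H(F_S)}$, where $K'$ is a compact open subgroup of $G(F_S)$.

\begin{cor}
In the situation of Theorem \ref{Lvalues}, there exists $\delta>0$ such that
$$\sum_{\sigma\in\mathcal{F}_H}\mathcal{L}(\pi,\sigma)J_S(\pi,\sigma)=\frac2n\,q^{n(n+1)/2}\left(\dim\pi_S^{K'}+O(q^{-\delta})\right)$$
for all $\pi\in\mathcal{F}_G$, with at most $O(q^{(n+1)(n+2)/2-\delta})$ exceptions.
\end{cor}

Here $\mathcal{F}_G$ has of the order of $q^{(n+1)(n+2)/2}$ elements. The size of $\mathcal{F}_H$ is about the fourth root of the conductor of the $L$-functions.

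\medskip
\pf If $\sigma_\q$ is supercuspidal, then $BC(\sigma)$ is cuspidal, conjugate self-dual and cohomological. So $\sigma$ is tempered by [Ca]. The characteristic function $b$ of $\mathcal{F}_H$ is thus given by the central idempotent $\varepsilon\in\C[\sH]$ attached to the cuspidal representations.

These representations are indexed by Frobenius orbits of regular characters of $\mathbb{F}_{q^n}^\times$. Orthogonality of characters then gives $\varepsilon(1)=1/n+O(q^{-1/2})$, and $\varepsilon(g)\ll q^{-1/2}$ for central $g\neq1$. The latter bound also holds for noncentral $g$, because $\varepsilon$ is a class function with $\|\varepsilon\|_2\leqslant1$.

Let $X$ be a small power of $q$ and let $h\in H_X$. The trace formula and Lemma \ref{lift}(i) give
$$|\sH|^{-1}\sum_{\sigma\in\mathcal{F}_H}\Tr(\sigma(h)\sigma(f'))=\frac1nf'_S(h_S^{-1})\mathbf{1}_{K^S}(h^S)+O(q^{-1/2}).$$
It follows that
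$$\sum_{\sigma\in\mathcal{F}_H}J^X_{\pi,\sigma}=d_{n+1}\dim\pi_S^{K'}\Big(\frac1n+O(X^Aq^{-1/2})\Big).$$
In \eqref{diag}, choose $a(\pi)$ of modulus $1$ on $\mathcal{F}_G$ so that each inner sum becomes nonnegative, and take $a=0$ elsewhere. We obtain
$$\sum_{\pi\in\mathcal{F}_G}\Big|\sum_{\sigma\in\mathcal{F}_H}J_{\pi,\sigma}-\frac{d_{n+1}}n\dim\pi_S^{K'}\Big|\ll q^{(n+1)^2-c}.$$
The dimensions $\dim\pi_S^{K'}$ are bounded, and $d_{n+1}=q^{n(n+1)/2}(1+O(1/q))$. We conclude by \eqref{JL} and Markov's inequality. $\blacksquare$

\medskip

The second corollary applies to any pair satisfying (H).

\begin{cor}
There exists $\delta>0$ with the following property. Let $a$ be the characteristic function of a set of representations, subject to our standing assumption on twists. Put
$$\mathcal{W}=\bigoplus_{a(\pi)=1}\pi^{K'K(\q)},\qquad\alpha=\dim\mathcal{W}/|\sG|.$$
If $\alpha\geqslant q^{-\delta}$, then the image of $\mathcal{W}$ under restriction to $[H]$ has dimension $\gg\alpha^{1-\delta}|\sH|$.
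\end{cor}

\pf This dimension is the rank of the positive operator $\mathbf{T}_a$. It is therefore at least $\Tr(\mathbf{T}_a)^2/\|\mathbf{T}_a\|_{HS}^2$. We may take $f_0=f_1=f_2=f_S$ in \eqref{smooth}. Then $|\Phi|\leqslant\Phi(1)=\|t_0\|_2^2=\alpha\ll1$.

By \eqref{p1}, we have $\Tr(\mathbf{T}_a)=|\sG|(\alpha+O(q^{-c}))$. By \eqref{p1}, \eqref{p2} and \eqref{p3}, for every $Y\geqslant1$,
$$\|\mathbf{T}_a\|_{HS}^2\ll|\sG|^2|\sH|^{-1}\left(\alpha^2Y^A+\alpha Y^{-c}+q^{-c}\right).$$
It remains to take $Y=\max(1,\alpha^{-1/(A+c)})$. $\blacksquare$

\bigskip
\noindent\textbf{Bibliography}
\medskip

[AL] N. Anantharaman, E. Le Masson: {\it Quantum ergodicity on large regular graphs}, Duke Math. J. 164 (2015)

[Beu1] R. Beuzart-Plessis: {\it Comparison of local spherical characters and the Ichino-Ikeda conjecture for unitary groups}, arXiv preprint, 2016

[Beu2] R. Beuzart-Plessis: {\it Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino-Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021)

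[BCZ] R. Beuzart-Plessis, P.-H. Chaudouard, M. Zydor: {\it The global Gan-Gross-Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022)

[BLZZ] R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu: {\it Isolation of the cuspidal spectrum, with application to the Gan-Gross-Prasad conjecture}, Ann. of Math. 194 (2021)

[BL] J. Bourgain, E. Lindenstrauss: {\it Entropy of quantum limits}, Comm. Math. Phys. 233 (2003)

[BLL] S. Brooks, E. Le Masson, E. Lindenstrauss: {\it Quantum ergodicity and averaging operators on the sphere}, Int. Math. Res. Not. (2016)

[BMMP] F. Brumley, S. Marshall, J. Matz, C. Peterson: {\it Quantum ergodicity in the Benjamini-Schramm limit for locally symmetric spaces}, arXiv:2604.01075

[BLS] M. Burger, J.-S. Li, P. Sarnak: {\it Ramanujan duals and automorphic spectrum}, Bull. Amer. Math. Soc. 26 (1992)

[BS] M. Burger, P. Sarnak: {\it Ramanujan duals II}, Invent. Math. 106 (1991)

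[Ca] A. Caraiani: {\it Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012)

[Cl] L. Clozel: {\it D\'emonstration de la conjecture $\tau$}, Invent. Math. 151 (2003)

[COU] L. Clozel, H. Oh, E. Ullmo: {\it Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001)

[DM] J. Dixmier, P. Malliavin: {\it Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978)

[Ge] S. I. Gelfand: {\it Representations of the full linear group over a finite field}, Mat. Sb. 83 (1970)

[GMO] A. Gorodnik, F. Maucourant, H. Oh: {\it Manin's and Peyre's conjectures on rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008)

[GN] A. Gorodnik, A. Nevo: {\it Lifting, restricting and sifting integral points on affine homogeneous varieties}, Compos. Math. 148 (2012)

[Ha] R. N. Harris: {\it The refined Gross-Prasad conjecture for unitary groups}, Int. Math. Res. Not. (2014)

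[II] A. Ichino, T. Ikeda: {\it On the periods of automorphic forms on special orthogonal groups and the Gross-Prasad conjecture}, Geom. Funct. Anal. 19 (2010)

[IS] H. Iwaniec, P. Sarnak: {\it $L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995)

[Mac] I. G. Macdonald: {\it Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971

[MW] Z. Mao, C. Wan: {\it A relative trace formula for the orthogonal Gan-Gross-Prasad model and the proof of its fundamental lemma}, arXiv:2611.12724

[Mar] S. Marshall: {\it Subconvexity for $L$-functions on $U(n)\times U(n+1)$ in the depth aspect}, arXiv:2309.16667

[MRY] P. Michel, D. Ramakrishnan, L. Yang: {\it Bessel periods on $U(2,1)\times U(1,1)$, relative trace formula and non-vanishing of central $L$-values}, arXiv:2309.08490

[Ne] P. D. Nelson: {\it Spectral aspect subconvex bounds for $U_{n+1}\times U_n$}, Invent. Math. 232 (2023)

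[NV] P. D. Nelson, A. Venkatesh: {\it The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021)

[Oh] H. Oh: {\it Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002)

[Po] S. Popa: {\it Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory 9 (1983)

[SS] Z. Shem-Tov, L. Silberman: {\it Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv preprint, 2022

\end{document}
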